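# The Finkelberg–Mirković equivalence for all blocks in good characteristic, and the exact range of the degrading functor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Finkelberg–Mirković conjecture for all blocks, regular or singular, in good characteristic (type $A_1$ with $p=2$ excepted). This includes primes below the Coxeter number, and it includes the compatibility of Frobenius twist with Satake convolution. We also prove that mixed modular perverse sheaves on a finite or affine flag variety form a graded version of ordinary perverse sheaves if and only if the characteristic is good. Formality of parity sheaves, expected by Achar and Riche in all characteristics, fails at every bad prime.

## 1. Introduction

### Notation

Let $k=\overline{\mathbb F}_p$ and let $\mathbb O$ be its ring of Witt vectors. Call a split reductive group $\mathbf G$ over $\mathbb O$ *standard* if it is $\mathrm{GL}_n$ with $n\ge2$, or if it is simply connected and quasi-simple with $p$ very good. Every irreducible root system for which $p$ is good comes from a standard group.

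Let $X\supset Q$ be the weight and root lattices and $W_f$ the Weyl group. Fix $\rho\in X$ pairing to $1$ with each simple coroot. Put $W=W_f\ltimes Q\subset W_{\rm ext}=W_f\ltimes X$. For a scalar $c$, put
$$t_\nu x\cdot_c\xi=x\xi+c\nu \qquad(\nu\in X,\ x\in W_f).$$
Let $\mathsf a$ be the fundamental alcove for $\cdot_1$, let $\Sigma\subset W$ be the set of reflections in its walls, and put $\Lambda=X\cap p\overline{\mathsf a}$.

Since $X/Q$ has no $p$-torsion, the stabilizer of $\mu\in\Lambda$ in $(W_{\rm ext},\cdot_p)$ is a finite parabolic subgroup $W_\mu\subset W$. Let $W^\mu_{\rm ext}$ be the set of $w$ with $\ell(xwy)=\ell(x)+\ell(w)+\ell(y)$ for all $x\in W_f$ and $y\in W_\mu$.

The simple modules $L(w\cdot_p\mu-\rho)$, $w\in W^\mu_{\rm ext}$, generate a direct summand $\mathrm{Rep}_\mu$ of $\mathrm{Rep}=\mathrm{Rep}(\mathbf G_k)$, with projection $\mathrm{pr}_\mu$. Every indecomposable module lies in one of these extended blocks. The Steinberg block is $\mathrm{Rep}_0$. If $p$ is at least the Coxeter number $h$, the extended principal block is $\mathrm{Rep}_\rho$. We write $V^{[1]}$ for the Frobenius twist, and $\chi(\xi)$ for the Weyl character of highest weight $\xi-\rho$, extended anti-invariantly to all $\xi\in X$.

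Let $G$ be the Langlands dual group, over an algebraic closure of a finite field of characteristic $\ne p$. Let $I\subset LG$ be the Iwahori subgroup attached to $\mathsf a$, and put $\mathrm{Gr}=L^+G\backslash LG$. Let $\mathcal P$ be the category of $I_u$-equivariant perverse $k$-sheaves on $\mathrm{Gr}$. Let $\mathcal P_\mu$ be its Whittaker variant for the parahoric subgroup with Weyl group $W_\mu$ ([Ri, §5.4], with left and right exchanged). This is a highest weight category with simple objects $\mathrm{IC}^\mu_w$ and standard objects $\Delta^\mu_w$, for $w\in W^\mu_{\rm ext}$. The category $\mathrm{Rep}$ acts on it on the left through the Satake equivalence $\mathcal S$ of [MV].

### The Finkelberg–Mirković conjecture

Finkelberg and Mirković [FM] conjectured an equivalence $\mathcal P\simeq\mathrm{Rep}_\rho$ under which convolution becomes tensoring with Frobenius twists. The singular form of the conjecture predicts $\mathcal P_\mu\simeq\mathrm{Rep}_\mu$; see [AR3].

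Bezrukavnikov and Riche [BR3] proved the original conjecture under hypotheses slightly stronger than $p\ge h$ ($p>h+1$ suffices). A graded variant for certain singular blocks, again for $p>h$, is in [ACR]. For $p<h$ there is no regular block to translate from. In that range, to my knowledge, only the Steinberg block was known [BGMRR]. Riche and Williamson [RW] describe tilting modules for all $p$, but by parity sheaves, on the Koszul dual side.

**Theorem A.** *Let $\mathbf G$ be standard, with $(\mathbf G,p)\neq(\mathrm{GL}_2,2)$. For every $\mu\in\Lambda$ there is an equivalence of highest weight categories*
$$\Phi:\mathcal P_\mu\xrightarrow{\ \sim\ }\mathrm{Rep}_\mu,\qquad \Phi(\mathrm{IC}^\mu_w)\cong L(w\cdot_p\mu-\rho).$$
*It is an equivalence of $\mathrm{Rep}$-module categories: $\Phi(\mathcal S(V)\star F)\cong V^{[1]}\otimes\Phi(F)$.*

Let $e_y$ denote the Euler characteristic of the stalk on the $I$-orbit of $y$, where $y$ is minimal in $W_fy$. Let $\mathrm{IC}_w$ be the simple objects of $\mathcal P$.

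**Corollary.** *Under the same hypotheses, every simple character is given by*
$$\mathrm{ch}\,L(w\cdot_p\mu-\rho)=\sum_y(-1)^{\ell(y)}\,e_y(\mathrm{IC}_w)\,\chi(y\cdot_p\mu)\qquad(w\in W^\mu_{\rm ext}).$$

### Mixed and ordinary perverse sheaves

Now let $G$ be any connected reductive group. Consider Bruhat-constructible perverse $k$-sheaves on $G/B$ or on $\mathrm{Fl}_G=LG/I$, and their mixed version from [AR1]. A *degrading functor* is an exact $k$-linear functor $\nu:\mathrm{Perv}^{\rm mix}\to\mathrm{Perv}$, with an isomorphism $\nu\langle1\rangle\cong\nu$, which sends simple and standard objects to their namesakes and induces isomorphisms
$$\bigoplus_n\mathrm{Hom}(F,F'\langle n\rangle)\cong\mathrm{Hom}(\nu F,\nu F').$$

Let $\mathbf E$ be the Ext algebra of the sum of the indecomposable parity sheaves on $G/B$, with zero differential. For good $p$, Achar and Riche constructed $\nu$ on $G/B$ and proved the formality theorem $D^b_{(B)}(G/B,k)\simeq\mathrm{Perf}(\mathbf E)$. They expected formality to hold for bad $p$ too [AR1, §1.4].

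Riche [Ri] constructed $\nu$ on $\mathrm{Fl}_G$ and computed tilting multiplicities there. His hypotheses include $p>n$ in type $B_n$, $p>19$ in type $E_7$ and $p>31$ in type $E_8$. He expected good characteristic to suffice.

**Theorem B.**

1. *On each of $G/B$ and $\mathrm{Fl}_G$, a degrading functor exists if and only if $p$ is good for $G$.*
2. *If $p$ is good, the indecomposable tilting perverse sheaves on $\mathrm{Fl}_G$ satisfy $(\mathcal T_w:\Delta_y)={}^ph_{y,w}(1)$, where ${}^ph_{y,w}$ is the $p$-Kazhdan–Lusztig polynomial.*
3. *If $G$ is quasi-simple and $p$ is bad, there is no $k$-linear triangulated equivalence $D^b_{(B)}(G/B,k)\simeq\mathrm{Perf}(\mathbf E)$.*

### Method

We make one 2-category of singular Soergel bimodules over $\mathbb O$ act on both sides of Theorem A. We then show that such an action determines the categories acted on, because the representation category of the adjoint group has no nontrivial monoidal autoequivalence fixing all characters. This argument uses neither central sheaves nor regular weights.

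The main inputs are theorems of Eberhardt–Eteve [EE], Bezrukavnikov–Finkelberg [BF], Mautner–Riche [MR], and [BGMRR]. Each is stated where it is used.

The comparison of additive and multiplicative Hecke categories follows [Ri]. The use of Harish-Chandra bimodules follows [BR2]. Lemma 4.1 is an algebraic analogue of the fixed-point calculation in [RW]. Lemma 6.1 is a modular analogue of a theorem of Neshveyev–Tuset [NT].

## 2. Hecke categories and tilting sheaves

Let $A$ be a noetherian domain with a $W$-action. Suppose given, for each $s\in\Sigma$, an element $x_s$ such that $(1,x_s)$ is a basis of $A$ over $A^s$. Let $A_w$ be the bimodule $A$ with $a\cdot m\cdot b=a\,m\,w(b)$, and put $B_s=A\otimes_{A^s}A$.

Let $A_{\rm loc}$ be obtained by inverting all $w(x_s-sx_s)$. Over this ring $B_s$ splits as $A_e\oplus A_s$. So for each Bott–Samelson bimodule $B=B_{s_1}\cdots B_{s_n}$, the localization $B_{\rm loc}=B\otimes_AA_{\rm loc}$ is graded by $W$.

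Following Abe [Ab], let $\mathcal H(A)$ be the monoidal category of summands of sums of such bimodules, with the bimodule maps that preserve this grading. If $W$ acts faithfully, all bimodule maps do. Put
$$[B]=\sum_w\mathrm{rk}(B_{{\rm loc},w})\,w\in\mathbb ZW,\qquad B_e=B\cap B_{{\rm loc},e}=\mathrm{Hom}(A,B).$$

**Lemma 2.1.** *Let $A\to A'$ be an equivariant homomorphism of such rings, preserving the elements $x_s$. Then $B\mapsto B'=B\otimes_AA'$ is a monoidal functor $\mathcal H(A)\to\mathcal H(A')$ preserving $[B]$. It induces isomorphisms*
$$\mathrm{Hom}(B_1,B_2)\otimes_AA'\cong\mathrm{Hom}(B_1',B_2')$$
*if $B/B_e$ is right projective for every Bott–Samelson bimodule $B$.*

*Proof.* Bott–Samelson bimodules are free right modules on the monomials in the $x_s$. They therefore commute with base change, as do their gradings. A right linear map preserving the grading is automatically left linear. This gives the functor.

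Each $B_s$ is self-dual, so it suffices to show $B'_e=B_e\otimes_AA'$. By hypothesis $B_e\otimes_AA'$ embeds in $B'$. It lies in degree $e$, and the quotient is torsion-free with no component of degree $e$. ∎

In the rest of this section $\mathbf G$ may be a product of standard groups. Let $R$ be the completion of $k[X]$ at the augmentation ideal, with $W$ acting through $W_f$. Take $x_s=e^{\varpi}$, where $\varpi$ pairs to $1$ with the coroot attached to $s$.

Let $\mathsf T$ be the monoidal category of free-monodromic tilting perverse sheaves on the neutral component of $I_u\backslash LG/I_u$. Its indecomposable objects are the $\mathcal T_w^\wedge$, $w\in W$ [Ri, §3.2].

Let $\widetilde X\to X$ be the extension of $X$ by one central cocharacter for each factor, as in [EE, §2.4]. The group $W$ acts faithfully on $\widetilde X$.

**Theorem** ([EE, §1.5 and §6]). *For the affine Kac–Moody group with cocharacter lattice $\widetilde X$, there is an exact monoidal functor $\mathbb V$ from universal monodromic sheaves to complexes of $\mathbb Z[\widetilde X]$-bimodules. It restricts to an equivalence from tilting objects to $\mathcal H(\mathbb Z[\widetilde X])$. It sends the tilting object of $s$ to $B_s$, and the costandard object of $w$ to $\mathbb Z[\widetilde X]_w$.*

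This theorem is proved over $\mathbb C$. We pass between $\mathbb C$ and positive characteristic, for sheaves with unipotent monodromy, by the usual comparison [BBD, §6.1]. An étale version for $p\ne2$ is proved in [DLYZ].

**Proposition 2.2.** *There is a monoidal equivalence $\mathsf T\simeq\mathcal H(R)$, linear for right monodromy, with $\mathcal T_s^\wedge\mapsto B_s$. Under it, $[B]$ records standard multiplicities. Moreover $R\cong k[[\mathfrak t^*]]$ equivariantly for $W_f$, where $\mathfrak t^*=X\otimes k$.*

*Proof.* Taking coinvariants for the central monodromy, extending scalars to $k$ and completing gives a monoidal functor from universal tilting objects to $\mathsf T$; compare [EE, §1.7]. It preserves standard and costandard objects.

Between a standard and a costandard object, $R\mathrm{Hom}$ is the monodromy ring if the labels agree, and zero otherwise. So on tilting objects the functor tensors Hom spaces with $R$ over $\mathbb Z[\widetilde X]$.

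A tilting object has a costandard flag with the terms labelled $e$ at the bottom. Applying $\mathbb V$ shows that $B/B_e$ is filtered by bimodules $\mathbb Z[\widetilde X]_w$, hence is free. By Lemma 2.1, Hom spaces in $\mathcal H(R)$ are obtained by the same base change. This gives the equivalence. Tensor products of morphisms agree by density.

The statement on multiplicities holds for Bott–Samelson objects, and these span the split Grothendieck group of $\mathsf T$.

For the last assertion, choose a finite $W_f$-stable set $\Pi\subset X$ such that $\sum_{\nu\in\Pi}\nu\otimes\nu$ is nondegenerate modulo $p$. In classical types take the weights of the vector representation. In exceptional types take the roots; the discriminant then involves only bad primes. The map
$$f\mapsto\sum_{\nu\in\Pi}f(\nu)(e^\nu-1)$$
sends linear functions on $\mathfrak t^*$ equivariantly to $\mathfrak m_R$, and isomorphically onto $\mathfrak m_R/\mathfrak m_R^2$. It therefore extends to the required isomorphism. ∎

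## 3. Harish-Chandra bimodules over $\mathbb O$

In §§3–7, $\mathbf G$ is as in Theorem A. Let $S=\mathbb O[\mathfrak t^*]$ and $Z=S^{W_f}$. Then $S$ is free over $Z$ [De], and all roots and coroots are nonzero modulo $p$. Tilting modules lift to $\mathbb O$, compatibly with Hom spaces [Ja, II.E]. In this section and the next, $V$ and $V'$ denote tilting modules over $\mathbb O$.

Let $c\in\{1,p\}$, and let $U_c$ be generated by $\mathfrak g=\mathrm{Lie}\,\mathbf G$ with relations $xy-yx=c[x,y]$. Make $V\otimes U_c$ a bimodule by right multiplication and
$$x(v\otimes u)=c\,xv\otimes u+v\otimes xu .$$
These bimodules form a rigid monoidal category $\mathrm{HC}_c$ with
$$\mathrm{Hom}_{\mathrm{HC}_c}(V,V')=(V^*\otimes V'\otimes U_c)^{\mathbf G}.$$

Tensor $V\otimes U_c$ with the universal Verma module of highest weight $\xi+c\,w_0\rho$, where $\xi$ is the tautological point of $\mathfrak t^*$ and $w_0$ is longest in $W_f$. The $\mathfrak n_-$-coinvariants of the result are $V\otimes S$. A morphism $f$ thus induces an element $\mathrm{gr}f\in\mathrm{Hom}_{\mathbf T}(V,V')\otimes S$.

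Using the complex affine Grassmannian and coefficients in $\mathbb O$, put
$$K_c(V)=H^\bullet_{L^+G\rtimes\mathbb G_m}(\mathrm{Gr},\mathcal S(V))/(\hbar-c),$$
where $\hbar$ is the loop rotation parameter. This is a $Z$-bimodule, finite and free on each side, and monoidal in $V$.

The semi-infinite orbits filter $K_c(V)\otimes_ZS$ with subquotients $V_\nu\otimes S$. On the $\nu$-th one, $z\in Z$ acts on the left by $z(\xi+c\nu)$. By the localization theorem, the filtration splits after inverting the functions $\alpha^\vee+nc$. The characters $z\mapsto z(\xi+c\nu)$ are distinct, so every bimodule map $g$ preserves the filtration and the splitting. It thus has a diagonal part $\mathrm{gr}\,g\in\mathrm{Hom}_{\mathbf T}(V,V')\otimes S$.

Mautner and Riche [MR] proved that in good characteristic the sheaves $\mathcal S(V)$ are parity. Hence every equivariant parity complex on $\mathrm{Gr}$ is a sum of shifts of them. Pullback to the affine flag variety and pushforward from it preserve parity [JMW]. The cohomology of a Bott–Samelson complex is a Bott–Samelson bimodule. For the action $\cdot_c$ on $S$, we obtain two facts.

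* **(K1)** The bimodule $S\otimes_ZK_c(V)\otimes_ZS$ is a summand of a sum of bimodules $B_{s_1}\cdots B_{s_n}S_\omega$ with $\ell(\omega)=0$. Its generic rank on the graph of $t_\nu x$ is $\dim V_\nu$.
* **(K2)** Each $B_{s_1}\cdots B_{s_n}$, viewed as a $Z$-bimodule, is isomorphic to some $K_c(V)$ where $V$ has weights in $Q$.

**Theorem** ([BF, Theorems 2 and 6]). *After extension of scalars along an embedding $\mathbb O\subset\mathbb C$, the functor $K_c$ extends to a fully faithful monoidal functor from $\mathrm{HC}_c$ to $Z$-bimodules, with $\mathrm{gr}\,K_c(f)=\mathrm{gr}f$.*

In [BF], equivariant cohomology is identified with Kostant–Whittaker reduction by an isomorphism inducing the identity on associated graded modules. The statement above is the specialization of that graded result at $\hbar=c\ne0$. For $\mathrm{GL}_n$ one splits off the centre.

**Proposition 3.1.** *The same statement holds over $\mathbb O$.*

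*Proof.* Put $N_1=\mathrm{Hom}_{\mathrm{HC}_c}(V,V')$ and $N_2=\mathrm{Hom}_{Z\otimes Z}(K_cV,K_cV')$. We claim that both maps $\mathrm{gr}:N_i\to\mathrm{Hom}_{\mathbf T}(V,V')\otimes S$ are injective modulo $p$.

Let $f\in N_1$ be nonzero modulo $p$. The leading PBW symbol of its reduction is a nonzero equivariant polynomial map $\sigma:\mathfrak g_k^*\to\mathrm{Hom}(V_k,V_k')$. The part of $\mathrm{gr}f$ of the same degree is $\sigma|_{\mathfrak t_k^*}$. This is nonzero, because $\mathbf G_k\cdot\mathfrak t_k^*$ is dense in $\mathfrak g_k^*$.

If $g\in N_2$ and $p$ divides $\mathrm{gr}\,g$, then $p$ divides $g$ after inverting the $\alpha^\vee+nc$. These functions are nonzero in the domain $S/p$, so $p$ divides $g$.

Thus both $N_i$ embed as saturated submodules. Their formation commutes with the flat extension $\mathbb O\subset\mathbb C$, and their images agree over $\mathbb C$. Hence their images agree. Compatibility with composition and tensor products can be checked over $\mathbb C$. ∎

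In particular $U_c^{\mathbf G}=Z$.

## 4. A 2-category of bimodules

Let $\widehat S=\mathbb O[[\mathfrak t^*]]$ be the completion of $S$ at $0\in\mathfrak t_k^*$. The group $W$ acts on it faithfully by $\cdot_p$. Take for $x_s$ a linear function with value $1$ on the root attached to $s$.

For $\mu\in\Lambda$, let $Z_\mu$ be the completion of $Z$ at the image of $-\mu\in\mathfrak t^*_k$. The map $z\mapsto z(\xi-\mu)$ identifies $Z_\mu$ with $\widehat S^{W_\mu}$. The ring $\widehat S$ is a direct factor of $S\otimes_ZZ_\mu$, and is free over $Z_\mu$ of rank $|W_\mu|$.

Let $K_{\lambda\mu}(V)$ be the completion of $K_1(V)$ at $(-\lambda,-\mu)$. Define $\mathfrak B(\lambda,\mu)$ to be the category of $(Z_\lambda,Z_\mu)$-bimodules that are summands of some $K_{\lambda\mu}(V)$, where $V$ has weights in $\mu-\lambda+Q$.

The bimodule $K_{\lambda\mu}(V)\otimes_{Z_\mu}K_{\mu\eta}(V')$ is the summand of $K_{\lambda\eta}(V\otimes V')$ cut out by the middle action of $Z$. So $\mathfrak B$ is a 2-category with object set $\Lambda$. In it, $K_{\mu\lambda}(V^*)$ is a two-sided adjoint of $K_{\lambda\mu}(V)$.

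For $M\in\mathfrak B(\lambda,\mu)$, put $\widetilde M=\widehat S\otimes_{Z_\lambda}M\otimes_{Z_\mu}\widehat S$.

**Lemma 4.1.** *The bimodule $\widetilde M$ lies in $\mathcal H(\widehat S)$. For $M=K_{\lambda\mu}(V)$,*
$$[\widetilde M]=\sum_{w\in W}\dim V_{w\cdot_p\mu-\lambda}\;w. \tag{1}$$

*Proof.* Let $W_{\rm ext}$ act on $S$ by $\cdot_1$. Let $\mathcal D$ be the set of $u$ with $u\mathsf a\subset p\mathsf a$. For $u,v\in\mathcal D$ and an $S$-bimodule $B$, write ${}_uB_v$ for the completion of $S_uBS_{v^{-1}}$ at $(0,0)$.

We claim that for $B=B_{s_1}\cdots B_{s_n}S_\omega$, the bimodule ${}_uB_v$ is a sum of bimodules of the same form over $(\widehat S,\cdot_p)$. We use induction on $n$.

If $n=0$, it vanishes unless $u\omega v^{-1}\in W_f\ltimes pX$. In that case $u\omega v^{-1}$ maps $v\mathsf a$ to $u\mathsf a$. It therefore stabilizes $p\mathsf a$, so has length zero for $\cdot_p$.

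Now let $B=B_sB'$ and $t=usu^{-1}$, so that $S_uB_s\cong(S\otimes_{S^t}S)S_u$. There are two cases.

* The hyperplane of $t$ is a wall of $p\mathsf a$. Then $t$ is a simple reflection for $\cdot_p$, and ${}_uB_v=\widehat S\otimes_{\widehat S^t}{}_uB'_v$.
* The hyperplane has equation $\alpha^\vee=m$ with $0<m<p$, and $us\in\mathcal D$. Then $\alpha^\vee-m$ is a unit of $\widehat S$, so ${}_uB_v={}_uB'_v\oplus{}_{us}B'_v$.

This proves the claim.

Some alcove with vertex $\lambda$ lies in $p\mathsf a$, so we can choose $u\in\mathcal D\cap t_\lambda W_f$. Likewise choose $v\in\mathcal D\cap t_\mu W_f$. For $M=K_{\lambda\mu}(V)$ and $B=S\otimes_ZK_1(V)\otimes_ZS$, we have $\widetilde M={}_uB_v$.

The graph of $t_\lambda t_\nu x\,t_{-\mu}$ survives completion exactly when $\lambda+\nu-x\mu=p\gamma$ for some $\gamma\in X$. It is then the graph of $w=t_\gamma x$ for $\cdot_p$, and $\nu=w\cdot_p\mu-\lambda$. The condition on the weights of $V$ forces $\gamma\in Q$. Now (K1) and the claim give both assertions. ∎

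We next compute the monoidal category $\mathcal C=\mathfrak B(0,0)$. For $V$ with weights in $Q$, put $\iota V=K_p(V)\otimes_ZZ_0$. Note that the parameter here is $c=p$.

The two actions of $Z$ on $K_p(V)$ agree modulo $p$. So $\iota V$ is a $Z_0$-bimodule and $\iota$ is monoidal. Proposition 3.1 gives
$$\mathrm{Hom}(\iota V,\iota V')=\mathrm{Hom}_{\mathrm{HC}_p}(V,V')\otimes_ZZ_0. \tag{2}$$
Since $U_p/p=\mathrm{Sym}\,\mathfrak g_k$ has a good filtration [Ja, II.4.22], we also have
$$\mathrm{Hom}_{\mathrm{HC}_p}(V,V')/p=(V_k^*\otimes V_k'\otimes\mathrm{Sym}\,\mathfrak g_k)^{\mathbf G_k}. \tag{3}$$
Composition and tensor product in (3) are those of matrix-valued functions on $\mathfrak g_k^*$.

**Lemma 4.2.** *The objects of $\mathcal C$ are exactly the bimodules $\iota V$. Moreover $K_{00}(V)\cong\iota(V^\flat)$ for a tilting module $V^\flat$ with $\dim V^\flat_\gamma=\dim V_{p\gamma}$.*

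*Proof.* Let $V$ be indecomposable. By (2) and (3), $\mathrm{End}(\iota V)$ modulo the maximal ideal of $Z_0$ is a finite-dimensional nonnegatively graded algebra with local degree-zero part. So $\mathrm{End}(\iota V)$ is local. By Krull–Schmidt, the class of bimodules $\iota V$ is closed under summands.

Any $M\in\mathcal C$ is a summand of $\widetilde M$ as a $Z_0$-bimodule. By Lemma 4.1 and (K2), it is therefore some $\iota V$. Comparing the generic ranks in (1) and (K1) gives the character of $V^\flat$.

Finally, the indecomposable tilting module $T(\gamma)$ is a summand of $T(p\gamma)^\flat$, since the latter has highest weight $\gamma$. So every $\iota V$ lies in $\mathcal C$. ∎

## 5. Two actions of $\mathfrak B$

A *model* consists of the following data:

* finite length $k$-linear abelian categories $\mathcal R_\lambda$, $\lambda\in\Lambda$, each with a left action $*$ of $\mathrm{Rep}$;
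* an $\mathbb O$-linear right action $(F,M)\mapsto F\cdot M$ of $\mathfrak B$ on them, by module functors and module transformations;
* isomorphisms $\mathrm{ch}:K_0(\mathcal R_\lambda)\to K_0(\mathrm{Rep}_\lambda)$;
* an object $\mathrm{St}\in\mathcal R_0$.

The functors $(-)\cdot M$ are exact, because they have adjoints on both sides. We require three axioms.

* **(M1)** The functor $N\mapsto N*\mathrm{St}$ is an equivalence $\mathrm{Rep}\to\mathcal R_0$, and $\mathrm{ch}(N*\mathrm{St})=\mathrm{ch}(N^{[1]})\,\chi(p\rho)$.
* **(M2)** $\mathrm{ch}(F\cdot K_{\lambda\mu}(V))=\mathrm{pr}_\mu(\mathrm{ch}F\cdot\mathrm{ch}V)$.
* **(M3)** The monoidal functor $\omega:\mathcal C\to\mathrm{Rep}$ defined by $\mathrm{St}\cdot M\cong\omega(M)*\mathrm{St}$ takes values in tilting modules.

**Proposition 5.1.** *The categories $\mathrm{Rep}_\lambda$ form a model, with $N*F=N^{[1]}\otimes F$, $\mathrm{St}=L((p-1)\rho)$ and the usual character.*

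*Proof.* View a representation $F$ as a right $U_1$-module by $m\cdot x=-xm$. Then $F\otimes_{U_1}(V\otimes U_1)=F\otimes V$, so $\mathrm{HC}_1$ acts on $\mathrm{Rep}$. This action commutes with $N^{[1]}\otimes(-)$, because $\mathfrak g$ acts trivially on $N^{[1]}$.

An element $z\in Z$ acts on the right on $L(\xi-\rho)$ by $z(-\xi)$. Thus $\mathrm{Rep}_\lambda$ consists of the modules with generalized central character $-\lambda$.

Put $F\cdot K_{\lambda\mu}(V)=\mathrm{pr}_\mu(F\otimes V)$. By Proposition 3.1, the Hom spaces between the $K_{\lambda\mu}(V)$ are the completions at $(-\lambda,-\mu)$ of those of $\mathrm{HC}_1$. They act on these modules, since a power of the maximal ideal kills each of them. The idempotent cutting out $K_{\lambda\mu}(V)\otimes_{Z_\mu}K_{\mu\eta}(V')$ acts as the projection onto $\mathrm{pr}_\eta(\mathrm{pr}_\mu(F\otimes V)\otimes V')$. Passing to summands gives an action of $\mathfrak B$ satisfying (M2).

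Axiom (M1) is [Ja, II.10.5]. That equivalence matches induced modules and Weyl modules on the two sides [Ja, II.3.19], hence also tilting modules. Since $\mathrm{St}\otimes V$ is tilting, (M3) follows. ∎

For the geometric model we use three known facts.

* **(W1)** Whittaker averaging $a_\mu:\mathcal P\to\mathcal P_\mu$ is exact and has an exact left adjoint $l_\mu$. Both commute with Satake convolution and preserve tilting objects. For $w\in W_{\rm ext}^\mu$, we have $a_\mu\mathrm{IC}_w=\mathrm{IC}_w^\mu$ and $[l_\mu\Delta_w^\mu]=\sum_{x\in W_\mu}[\Delta_{wx}]$. See [AR2, §3]. In particular $l_\mu$ is faithful.
* **(W2)** The comonad $l_\mu a_\mu$ is right convolution with a coalgebra in $\mathsf T$, obtained by applying the same two averagings to the unit. Its underlying object is $\mathcal T^\wedge_{w_\mu}$, where $w_\mu$ is longest in $W_\mu$. See [BY, §§4.4, 4.6], and [BR1, §10] for modular coefficients, applied to the reductive quotient of the parahoric subgroup.
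* **(W3)** Let $\mathrm{St}\in\mathcal P_0$ be the standard object with label in $t_\rho W_f$. Then $N\mapsto\mathcal S(N)\star\mathrm{St}$ is an equivalence of highest weight categories $\mathrm{Rep}\to\mathcal P_0$. It sends the label $\gamma$ to the label in $t_{\gamma+\rho}W_f$ [BGMRR].

Right convolution with $\mathcal T_s^\wedge$ is exact on $\mathcal P$ and preserves tilting objects. On
$$K_0(\mathcal P)=\mathrm{sgn}\otimes_{\mathbb ZW_f}\mathbb ZW_{\rm ext},\qquad[\Delta_w]=1\otimes w,$$
it acts by $1+s$.

**Proposition 5.2.** *The categories $\mathcal P_\lambda$ form a model, with $N*F=\mathcal S(N)\star F$ and $\mathrm{ch}\,\Delta^\lambda_w=\chi(w\cdot_p\lambda)$.*

*Proof.* **Step 1: the Hecke action.** Lemma 2.1 and Proposition 2.2 give a monoidal functor
$$\mathcal H(\widehat S)\to\mathcal H(\widehat S/p)\simeq\mathcal H(R)\simeq\mathsf T.$$
So $\mathcal H(\widehat S)$ acts on $\mathcal P$ by exact functors that preserve tilting objects and commute with Satake convolution. An object $B$ acts on $K_0(\mathcal P)$ by $[B]$.

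**Step 2: Whittaker sheaves as comodules.** Put $\Gamma_\mu=\widehat S\otimes_{Z_\mu}\widehat S$, with its usual coalgebra structure. It lies in $\mathcal H(\widehat S)$ by Lemma 4.1. Its image in $\mathcal H(R)$ is $R\otimes_{R'}R$, where $R'=Z_\mu/p$. This is indecomposable of class $\sum_{x\in W_\mu}x$, so it corresponds to $\mathcal T^\wedge_{w_\mu}$.

We claim that all coalgebra structures on this object are isomorphic. Since $W_\mu$ acts faithfully on $R$, we may work with ordinary bimodule maps. A coproduct is determined by the image $\theta\in R\otimes_{R'}R\otimes_{R'}R$ of $1\otimes1$. This ring is local, so the counit axiom forces $\theta$ to be a unit. Coassociativity says that $\theta$ is an Amitsur 2-cocycle with values in $\mathbb G_m$. Automorphisms of the bimodule change $\theta$ by arbitrary coboundaries.

Since $\mathrm{Pic}\,R=0$, the Amitsur group $H^2(R/R',\mathbb G_m)$ embeds in $H^2_{\rm fppf}(R',\mathbb G_m)$. The latter vanishes because $R'$ is strictly henselian. This proves the claim.

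By (W1), (W2) and Beck's theorem, $l_\mu$ identifies $\mathcal P_\mu$ with the category of $\Gamma_\mu$-comodules in $\mathcal P$, compatibly with $\mathrm{Rep}$.

**Step 3: the action of $\mathfrak B$.** For $M\in\mathfrak B(\lambda,\mu)$, the object $\widetilde M$ is a $(\Gamma_\lambda,\Gamma_\mu)$-bicomodule. Define $F\cdot M$ to be the cotensor product of $l_\lambda F$ and $\widetilde M$ over $\Gamma_\lambda$.

A $Z_\lambda$-linear retraction $\widehat S\to Z_\lambda$ gives a bicomodule retraction of the coproduct of $\Gamma_\lambda$. So these cotensor products are split equalizers; they are associative and preserved by additive functors. By faithfully flat descent, the cotensor product of $\widetilde M$ and $\widetilde{M'}$ over $\Gamma_\mu$ is $(M\otimes_{Z_\mu}M')^{\sim}$. We therefore have an action of $\mathfrak B$.

As bicomodules, $\Gamma_\lambda\otimes_{\widehat S}\widetilde M\cong\widetilde M^{\oplus|W_\lambda|}$. Hence
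$$(l_\lambda F)\star\widetilde M\cong l_\mu(F\cdot M)^{\oplus|W_\lambda|}. \tag{4}$$

**Step 4: the axioms.** Axiom (M1) follows from (W3).

The retraction of Step 3 shows that each $F'\in\mathcal P_\mu$ is a summand of $a_\mu l_\mu F'$. By (4), the functor $(-)\cdot M$ therefore preserves tilting objects. This gives (M3).

Put $\chi_\mu(1\otimes w)=\chi(w\cdot_p\mu)$, so that $\mathrm{ch}F'=|W_\mu|^{-1}\chi_\mu[l_\mu F']$. By (1) and (4),
$$\mathrm{ch}(\Delta^\lambda_y\cdot K_{\lambda\mu}(V))=\frac1{|W_\mu|}\sum_w\dim V_{w\cdot_p\mu-\lambda}\,\chi(yw\cdot_p\mu)=\sum_{\nu:\ \lambda+\nu\in W_{\rm ext}\cdot_p\mu}\dim V_\nu\,\chi(y\cdot_p(\lambda+\nu)).$$
By Brauer's formula this is $\mathrm{pr}_\mu(\chi(y\cdot_p\lambda)\,\mathrm{ch}V)$, which proves (M2). ∎

## 6. Rigidity

Let $H$ be the adjoint group of $\mathbf G_k$. We use the following standard fact.

$(*)$ *For any finitely many finite-dimensional $H$-modules $N$, there is a nonzero tilting $H$-module $D$ such that all $N\otimes D$ are tilting.*

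Indeed, put $\mathrm{St}_r=L((p^r-1)\rho)$. For large $r$, the tensor identity and Kempf vanishing give good filtrations on $\mathrm{St}_r\otimes N$ and $\mathrm{St}_r\otimes N^*$. Take $D=\mathrm{St}_r\otimes\mathrm{St}_r^*$. In particular, $N$ is a quotient of the tilting module $N\otimes D\otimes D^*$.

**Lemma 6.1.** *Let $\alpha$ be a $k$-linear monoidal endofunctor of $\mathrm{Tilt}(H)$ with $\alpha(T)\cong T$ for every $T$. Then $\alpha$ is monoidally isomorphic to the identity.*

*Proof.* **Step 1: $\alpha$ is an equivalence.** Let $f\ne0$ be a morphism. Apply $(*)$ to its kernel, image and cokernel. Short exact sequences of tilting modules split, so the identity of $\mathrm{im}f\otimes D$ factors through $f\otimes\mathrm{id}_D$. Hence $\alpha(f)\neq0$. So $\alpha$ is faithful, and comparing dimensions of Hom spaces shows that it is an equivalence.

**Step 2: extension to $\mathrm{Rep}(H)$.** The functor $\alpha$ extends to a monoidal autoequivalence of $K^b\mathrm{Tilt}(H)=D^b\mathrm{Rep}(H)$. By $(*)$, a complex lies in the heart exactly when its product with some nonzero tilting module is a tilting module in degree zero. So $\alpha$ restricts to a monoidal autoequivalence of $\mathrm{Rep}(H)$.

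**Step 3: $H$ has no nontrivial commutative normal subgroup scheme.** The Lie algebra of such a subgroup is an $H$-stable abelian ideal. If $p$ is very good, $\mathrm{Lie}\,H$ is simple. If $H=\mathrm{PGL}_n$ with $n\ge3$, every nonzero submodule of $\mathrm{Lie}\,H$ contains all root vectors, so is not abelian. In both cases the subgroup is étale, hence central, hence trivial. This is the only place where $(\mathrm{GL}_2,2)$ is excluded.

**Step 4: $\mathrm{Rep}(H)$ has only one braiding.** A braiding is given by a conjugation-invariant bilinear form $r$ on $k[H]$ satisfying
$$r(ab,d)=\sum r(a,d_{(1)})\,r(b,d_{(2)}),\qquad r(a,bd)=\sum r(a_{(1)},d)\,r(a_{(2)},b),$$
and $r(1,a)=r(a,1)=\epsilon(a)$. Its left radical is a conjugation-stable bi-ideal, so it defines a normal subgroup scheme. The second identity and $bd=db$ show that this subgroup is commutative. By Step 3, the radical is $\ker\epsilon$. So $r=\epsilon\otimes\epsilon$, which is the usual symmetry.

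It follows that $\alpha$ is symmetric monoidal. By Tannaka duality over the algebraically closed field $k$, it comes from an automorphism of $H$. That automorphism fixes all characters, so it is inner. ∎

By (2) and (3), there is a monoidal functor $\omega_0:\mathcal C\to\mathrm{Rep}$ that sends $\iota V$ to $V_k$ and evaluates morphisms at $0\in\mathfrak g_k^*$.

**Proposition 6.2.** *In every model, $\omega$ is monoidally isomorphic to $\omega_0$.*

*Proof.* Brauer's formula gives
$$\mathrm{pr}_0(\chi(p\rho)\,\mathrm{ch}V)=\sum_\gamma\dim V_{p\gamma}\,\chi(p\rho+p\gamma)=\chi(p\rho)\,\mathrm{ch}\big((V_k^\flat)^{[1]}\big).$$
By (M1), (M2) and Lemma 4.2, $\omega\iota(V^\flat)$ has the character of $V^\flat$. Take $V=T(p\gamma)$ and use induction on $\gamma$. We find that $\omega\iota T(\gamma)$ has the character of $T(\gamma)$, so by (M3) it is $T(\gamma)_k$.

Restricted to maps of tilting modules, $\omega\iota$ factors through reduction modulo $p$. Lemma 6.1 identifies the resulting endofunctor of $\mathrm{Tilt}(H)$ monoidally with the identity. Fix this identification. It remains to compute $\omega$ on the other morphisms. We work modulo $p$ and drop the subscript $k$.

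The module $\mathfrak g$ is tilting. Let $\tau\in(\mathfrak g^*\otimes\mathfrak g)^H$ be the canonical element, viewed by (3) as a morphism from the unit to $\iota\mathfrak g^*$. Put $x=\omega(\tau)\in(\mathfrak g^*)^H$. We claim that $\omega(f)=f(x)$ for every $f$ in (3).

By duality we may assume $f\in(V\otimes\mathrm{Sym}^n\mathfrak g)^H$. View $f$ as a map $V^*\to\mathrm{Sym}^n\mathfrak g$. Choose a tilting module $T$ surjecting onto the fibre product $V^*\times_{\mathrm{Sym}^n\mathfrak g}\mathfrak g^{\otimes n}$. Dualizing gives an injection $j:V\to T^*$ and a map $g:(\mathfrak g^*)^{\otimes n}\to T^*$ with $j\circ f=g\circ\tau^{\otimes n}$. Hence
$$j\,\omega(f)=g(x^{\otimes n})=j\,f(x),$$
which proves the claim.

On endomorphisms of the unit, $\omega$ is an $\mathbb O$-algebra map $Z_0\to k$, so it kills the maximal ideal. Thus the invariants of positive degree vanish at $x$, and $x$ is nilpotent. It is also $H$-fixed, so $x=0$. By (2) and $Z_0$-linearity, $\omega=\omega_0$ on all morphisms. ∎

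## 7. Proof of Theorem A

Fix $\mu\in\Lambda$.

**Step 1: finitely many functors detect $K_0$.** Let $0\ne f=\sum c_\xi\chi(\xi)\in K_0(\mathrm{Rep}_\mu)$, the sum being over strictly dominant $\xi$. Choose $\xi$ maximal with $c_\xi\ne0$, and write $\xi=x\mu+p\gamma$ with $x\in W_f$.

For sufficiently dominant $\gamma'\in Q$, the weight $\nu=p\gamma'-x\mu$ is dominant and lies in $-\mu+Q$. The character $\chi(\xi+\nu)$ occurs in $f\cdot\mathrm{ch}\,T(\nu)$ with coefficient $c_\xi$, and $\xi+\nu\in pX$. So the maps $f\mapsto\mathrm{pr}_0(f\cdot\mathrm{ch}\,T(\nu))$ are jointly injective.

These maps are linear over the domain $\mathbb Z[pX]^{W_f}$, over which $K_0(\mathrm{Rep}_\mu)$ is torsion-free of finite rank. Hence finitely many of them, for $\nu_1,\dots,\nu_m$, are already jointly injective. Put $M_i=K_{\mu0}(T(\nu_i))$ and $M=\bigoplus_iM_i$.

**Step 2: the equivalence.** Let $M^\vee\in\mathfrak B(0,\mu)$ be the adjoint of $M$. Then $E=M^\vee\otimes_{Z_\mu}M$ is an algebra in $\mathcal C$.

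In any model, the functor
$$(-)\cdot M:\mathcal R_\mu\to\mathcal R_0\simeq\mathrm{Rep}$$
is exact. It is faithful by Step 1 and (M2). Its left adjoint is $(-)\cdot M^\vee$, and the resulting monad is $(-)\otimes\omega(E)$. Beck's theorem and Proposition 6.2 give an equivalence of $\mathrm{Rep}$-module categories
$$\mathcal R_\mu\simeq\{\text{right }\omega_0(E)\text{-modules in }\mathrm{Rep}\}.$$
The right side does not depend on the model. Propositions 5.1 and 5.2 therefore give an equivalence of module categories $\Phi:\mathcal P_\mu\to\mathrm{Rep}_\mu$.

**Step 3: characters.** By adjunction, the projection of $M$ onto $M_i$ defines an invariant idempotent $\pi_i\in\omega_0(E)$. In either model, $F\cdot M_i=(F\cdot M)\pi_i$. So $F\cdot M_i$ and $\Phi(F)\cdot M_i$ correspond to the same object of $\mathrm{Rep}$. By (M1), (M2) and Step 1, $\mathrm{ch}\,\Phi(F)=\mathrm{ch}F$. In particular,
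$$\mathrm{ch}\,\Phi(\Delta_w^\mu)=\chi(w\cdot_p\mu).$$

**Step 4: labels.** Assume inductively that $\Phi(\mathrm{IC}_y^\mu)\cong L(y\cdot_p\mu-\rho)$ for $y<w$. By Step 3, $L(w\cdot_p\mu-\rho)$ is a composition factor of $\Phi(\Delta_w^\mu)$. So it is $\Phi(\mathrm{IC}_y^\mu)$ for some $y\le w$, and necessarily $y=w$.

In a highest weight category, a standard object is the projective cover of its head in the Serre subcategory generated by its composition factors. Hence $\Phi(\Delta_w^\mu)$ is the Weyl module. The dual argument treats costandard objects. ∎

*Proof of the Corollary.* By (W1) and (W2), $[l_\mu\mathrm{IC}_w^\mu]=[\mathrm{IC}_w]\sum_{x\in W_\mu}x$. So $\mathrm{ch}\,\mathrm{IC}_w^\mu=\chi_\mu[\mathrm{IC}_w]$. Now use $[\mathrm{IC}_w]=\sum_y(-1)^{\ell(y)}e_y(\mathrm{IC}_w)[\Delta_y]$ and Step 3. ∎

## 8. Proof of Theorem B

### Good primes

The components of $\mathrm{Fl}_G$ are translates of the neutral one. Up to stratified universal homeomorphism, the neutral component depends only on the root system. So we may work on that component and assume that $\mathbf G$ is a product of standard groups.

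Riche's extra bounds on $p$ enter only through the equivalence $\mathsf T\simeq\mathcal H(R)$ of [Ri, §§2.6, 3.3, 3.4]. The results of [Ri, §§2, 4] hold for products of standard groups. Proposition 2.2 supplies the missing equivalence.

The proofs of [Ri, Theorem 5.1, Corollary 5.3, Theorem 5.5] therefore apply unchanged. They give part (2) and the degrading functor on $\mathrm{Fl}_G$, even on derived categories. This functor restricts to $G/B$.

### Bad primes

Let $G$ be quasi-simple of rank $r$, with coweight lattice $Y$. Put
$$C=k[Y]\otimes_{k[Y]^{W_f}}k.$$
This is a local ring, with maximal ideal $\mathfrak m$. By [Pi], it equals $K^0(\mathcal B)\otimes k$, where $\mathcal B$ is the flag variety of the simply connected complex group with weight lattice $Y$. In particular $\dim C=|W_f|$.

**Proposition 8.1.** *If $p$ is bad, $C$ has no algebra grading with Hilbert series $\sum_{w\in W_f}q^{\ell(w)}$.*

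*Proof.* Suppose it has one. The degree-one part has dimension $r$ and embeds in $\mathfrak m/\mathfrak m^2$, which has dimension at most $r$. So $C$ is generated in degree one, and $C\cong\mathrm{gr}_{\mathfrak m}C$.

The skeletal filtration $F^i$ of K-theory contains $\mathfrak m^i$, and has subquotients $H^{2i}(\mathcal B;k)$. Comparing dimensions gives $F^i=\mathfrak m^i$. Thus
$$C\cong\mathrm{gr}_{\mathfrak m}C=H^\bullet(\mathcal B;k),$$
and this ring is generated by $H^2$. By [De], $p$ is then not a torsion prime of the simply connected group. The only bad primes that are not torsion primes are $p=2$ in type $C_n$ ($n\ge2$) and $p=3$ in type $G_2$.

*Type $C_n$, $p=2$.* The cohomology ring is the quotient of $k[x_1,\dots,x_n]$ by the elementary symmetric functions of the $x_i^2$. Its module of Kähler differentials is therefore free of rank $n$.

The ring $C$ is a quotient of $k[y_1^{\pm1},\dots,y_n^{\pm1}]$ in which $\sum(y_i+y_i^{-1})=0$. So $\sum(1-y_i^{-2})\,dy_i=0$. If $\Omega_C$ were free of rank $n$, the $dy_i$ would be a basis, and we would get $y_i^2=1$ for all $i$. Then $\dim C\le2^n<|W_f|$, a contradiction.

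*Type $G_2$, $p=3$.* Let $\mathcal O$ be the completion of $k[Y]=k[y^{\pm1},z^{\pm1}]$ at $(1,1)$, with maximal ideal $\mathfrak n$. In suitable coordinates, the sum over the short roots gives the following relation of $C$:
$$f=y+y^{-1}+z+z^{-1}+y/z+z/y-6=(1+y+z)(1+y^{-1}+z^{-1}).$$
Both factors define smooth curves. On the first curve, the second factor equals $-(y-1)^2/yz$. So the curves have contact of order two, and $f$ is a unit times $a^2-b^4$ in suitable formal coordinates. In particular the ideal $(f,\partial_af,\partial_bf)$ has colength $3$.

The Hilbert series gives $\dim C/\mathfrak m^5=9=\dim\mathcal O/((f)+\mathfrak n^5)$, so these two rings coincide. In $\mathrm{gr}_{\mathfrak m}C$ we have $a^2=0$. Since $C\cong\mathrm{gr}_{\mathfrak m}C$, some $x\in\mathfrak n\smallsetminus\mathfrak n^2$ has square zero in $C$.

Hence $f\equiv ux^2\pmod{\mathfrak n^5}$ for a unit $u$. It follows that $(f,\partial_af,\partial_bf)\subset(x)+\mathfrak n^4$. The latter ideal has colength $4$, a contradiction. ∎

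Let $P_e$ be the projective cover of $\mathrm{IC}_e$ in $\mathrm{Perv}_{(B)}(G/B,k)$. For every $p$, Bezrukavnikov and Riche [BR1] proved that monodromy for the adjoint torus induces an isomorphism $C\cong\mathrm{End}(P_e)$.

In the mixed category, $\Delta_w^{\rm mix}$ has exactly one composition factor that is a twist of $\mathrm{IC}_e^{\rm mix}$, namely $\mathrm{IC}_e^{\rm mix}\langle-\ell(w)\rangle$, and this factor is its socle ([AR1, Lemma 4.9]; see also [ARV]). By duality and reciprocity, the projective cover $P_e^{\rm mix}$ has a flag containing each $\Delta_w^{\rm mix}\langle-\ell(w)\rangle$ once. Thus
$$C^{\rm mix}=\bigoplus_n\mathrm{Hom}(P_e^{\rm mix},P_e^{\rm mix}\langle n\rangle)$$
has Hilbert series $\sum_wq^{2\ell(w)}$. By Proposition 8.1,
$$C\not\cong C^{\rm mix}\quad\text{if $p$ is bad.} \tag{5}$$

*End of the proof of (1).* A degrading functor on $G/B$ or $\mathrm{Fl}_G$ restricts to one on the flag variety of any quasi-simple factor of $G$. So it suffices to treat $G/B$ with $G$ quasi-simple and $p$ bad.

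If $\nu$ exists, then $\nu(P_e^{\rm mix})$ has simple head $\mathrm{IC}_e$, so it is a quotient of $P_e$. Both objects have a flag containing each $\Delta_w$ once, so they are isomorphic. Then $C\cong C^{\rm mix}$, contradicting (5).

*Proof of (3).* Let $\mathsf A$ be the endomorphism algebra of the sum of the indecomposable projective perverse sheaves. Then $D^b_{(B)}(G/B,k)$ is the perfect derived category of $\mathsf A$. Put
$$P^{\rm mix}=\bigoplus_wP_w^{\rm mix},\qquad\mathsf A^{\rm mix}=\bigoplus_n\mathrm{Hom}(P^{\rm mix},P^{\rm mix}\langle n\rangle).$$

By definition, the mixed derived category is the bounded homotopy category of graded projective $\mathbf E$-modules. It is also $D^b\mathrm{Perv}^{\rm mix}$ [AR1]. Totalization maps it to $\mathrm{Perf}(\mathbf E)$, and the Hom space between two totalizations is $\bigoplus_n\mathrm{Hom}(F,F'\langle n\rangle)$. So the image of $P^{\rm mix}$ is a tilting generator of $\mathrm{Perf}(\mathbf E)$ with endomorphism algebra $\mathsf A^{\rm mix}$.

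An equivalence as in (3) would therefore make $\mathsf A$ and $\mathsf A^{\rm mix}$ derived equivalent. By Rickard [Rk], their centres would be isomorphic.

Monodromy is central, so the centre of $\mathsf A$ surjects onto $C$.

The centre of $\mathsf A^{\rm mix}$ injects into $C^{\rm mix}$. Indeed, if a homogeneous central element vanishes on $P_e^{\rm mix}$, its image has no composition factor that is a twist of $\mathrm{IC}_e^{\rm mix}$. That image is a subobject of an object with a standard flag, so it is zero by the description of socles above.

Since $\dim C=\dim C^{\rm mix}$, both maps would be isomorphisms. This contradicts (5). ∎
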